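\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\indi}{\mathbf 1}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The edge of the semicircle for heavy tailed matrices]{Sine and critical statistics at the edge of the semicircle for Heavy Tailed Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the local eigenvalue statistics of a heavy tailed real Wigner matrix at the edge of the semicircle. When the tail exponent satisfies $2<\alpha<10/3$, the edge dissolves: the limit is the GOE sine process, at an explicit scale. At $\alpha=10/3$ we obtain a new one-parameter family of point processes, which joins the Airy process to a Poisson process.

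\medskip\noindent\textsc{R\'esum\'e.}
Nous d\'eterminons la statistique locale du spectre d'une matrice de Wigner \`a queue lourde au bord du demi-cercle. Pour $2<\alpha<10/3$, la limite est le processus sinus du GOE. Pour $\alpha=10/3$ appara\^it une nouvelle famille de processus ponctuels, qui relie le processus d'Airy \`a un processus de Poisson.
\end{abstract}
\maketitle

\section{Introduction and Notation}

The spectrum of a Wigner matrix with tail exponent $2<\alpha<4$ has two well understood parts. The largest eigenvalues come from the largest entries and are asymptotically Poissonian, as Auffinger, Ben Arous and P\'ech\'e \cite{ABP} proved following Soshnikov \cite{Sos}. Strictly inside the semicircle, the local statistics are those of the GOE, by a theorem of Aggarwal \cite{Agg}. We determine the local statistics at the place where the two parts meet.

Let $(a_{ij})_{1\le i\le j\le n}$ be independent copies of a real random variable $a$ with $\E a=0$ and $\E a^2=1$. We assume that, on some half-line, $|a|$ has a positive $C^1$ density $f$ with
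\begin{equation}\label{tail}
\lim_{t\to\infty}\frac{tf'(t)}{f(t)}=-1-\alpha,\qquad \alpha>2.
\end{equation}
This is a smooth form of regular variation, satisfied for instance by the Pareto and Student laws. Let $H$ be the symmetric matrix with entries $a_{ij}/\sqrt n$, and let $\lambda_1\ge\dots\ge\lambda_n$ be its eigenvalues. The edge of the semicircle is at $2$. We write $\mathrm{Sine}_1$ for the bulk limit of the GOE, with intensity one. Point processes converge in distribution for the vague topology.

\begin{theorem}\label{thm:sine}
Assume \eqref{tail} with $2<\alpha<10/3$, and set
\[
\varepsilon_n=\frac{\pi\alpha}{2}\,n\,\Pro(|a|>\sqrt n),\qquad
\varrho(t)=\frac1\pi\Im\sqrt{t+\cot\frac{\pi\alpha}2+i}.
\]
For every fixed $t\in\R$, the points $n\sqrt{\varepsilon_n}\,\varrho(t)\,(\lambda_j-2-t\varepsilon_n)$, $1\le j\le n$, converge to $\mathrm{Sine}_1$.
\end{theorem}

In particular, the eigenvalues at the energy $2$ have bulk statistics, with spacing $n^{\alpha/4-3/2+o(1)}$. The exponent runs from $-1$ to $-2/3$ as $\alpha$ runs from $2$ to $10/3$.

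To describe the endpoint $\alpha=10/3$, let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy process, that is, the edge limit of the GOE. Let $\varrho_{\Ai}$ be its intensity. Its renormalized Stieltjes transform is the limit in probability
\begin{equation}\label{sAi}
s_{\Ai}(\zeta)=\lim_{y\to\infty}\Big[\sqrt{iy}+\sum_j\Big(\frac1{\mathfrak a_j-\zeta}-\frac1{\mathfrak a_j-iy}\Big)\Big].
\end{equation}
For a finite family $\mathbf w=(w_1,\dots,w_p)$ of real numbers, take independent standard Gaussian vectors $g_j\in\R^p$ and put
\begin{equation}\label{sw}
\cQ(\zeta)=s_{\Ai}(\zeta)I+\sum_j\frac{g_jg_j^T-I}{\mathfrak a_j-\zeta},\qquad
s_{\mathbf w}=s_{\Ai}-\partial_\zeta\log\det(\diag\mathbf w-\cQ).
\end{equation}
The poles of $s_{\mathbf w}$ form the Airy process with $p$ critical spikes.

\begin{theorem}\label{thm:crit}
Let $\mathbf w$ be a Poisson process on $\R$ with constant intensity $\gamma\ge0$. As $K\to\infty$, the poles of $s_{\mathbf w\cap[-K,K]}$ converge to a point process $\Xi_\gamma$.

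Assume \eqref{tail} and $t^{10/3}\,\Pro(|a|>t)\to3\gamma/5$. Then the points $n^{2/3}(\lambda_j-2)-\pi\gamma/\sqrt3$ converge to $\Xi_\gamma$.
\end{theorem}

The process $\Xi_0$ is the Airy process, so the degenerate case $\gamma=0$ covers every $\alpha>10/3$. For $\gamma>0$ the limit has no largest point.

\begin{theorem}\label{thm:prop}
Let $\gamma>0$.
\begin{enumerate}
\item[(a)] The intensity of $\Xi_\gamma$ is
$\displaystyle t\mapsto\int_\R\frac{\gamma\,\varrho_{\Ai}(t')}{(t-t')^2+\pi^2\gamma^2}\,dt'$.
\item[(b)] As $u\to+\infty$, the points $\sqrt t-u$, for $t\in\Xi_\gamma\cap(0,\infty)$, converge to a Poisson process with intensity $\gamma$.
\item[(c)] As $\gamma\to0$, $\Xi_\gamma$ converges to the Airy process.
\end{enumerate}
\end{theorem}

Let us compare these results with earlier work. It was asked in \cite{ABP} whether there is a transition between the Tracy--Widom and the Poisson regimes. The natural place to look was $\alpha=4$, following Biroli, Bouchaud and Potters \cite{BiBoP}. For $\lambda_1$ this threshold is correct. Lee and Yin \cite{LY} showed that $\lambda_1$ is Tracy--Widom if and only if $t^4\Pro(|a|>t)\to0$. Diaconu \cite{Dia} and Han \cite{Han} found a deformed Fr\'echet law for $\lambda_1$ when $\alpha=4$. Those results do not describe the spectrum near $2$ once outliers are present. Theorems \ref{thm:crit} and \ref{thm:prop} show that the two regimes merge into a single point process at $\alpha=10/3$. Theorem \ref{thm:sine} shows that heavier tails produce neither of them at the edge.

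The exponent has a simple explanation. An entry $|H_{ij}|=\theta$ acts as a spike of strength $\theta$. It is critical, in the sense of Baik, Ben Arous and P\'ech\'e \cite{BBP}, when $\theta=1+O(n^{-1/3})$. There are about $n^{5/3-\alpha/2}$ such entries.

Finitely many critical spikes were treated for real Gaussian matrices by Bloemendal and Vir\'ag \cite{BV}. Functions like $\cQ$ appear in \cite{BGS,BWZ}, and related corner processes in \cite{LS,NV}. For complex Gaussian matrices, Borodin and P\'ech\'e \cite{BP} obtained multiparameter Airy kernels. Here the spikes are unbounded in number and lie on both sides of the critical value. We do not treat sample covariance matrices, nor the case where $\alpha=10/3$ and $t^{10/3}\Pro(|a|>t)$ has no finite limit.

Section \ref{sec:trunc} separates the large entries from the small ones, by conditioning as in \cite{Agg}. Section \ref{sec:small} treats the rows without large entries, by a comparison in the spirit of \cite{LY,KY}. In Section \ref{sec:add} we put the other rows back one block at a time, and move the spectral parameter so that the Stieltjes transform is nearly a martingale. This is a discrete version of the method of characteristics, see \cite{vSW}. Theorem \ref{thm:sine} is proved in Section \ref{sec:sine}. There we plant a few extra near-critical entries. They are undetectable in total variation, yet they act on the nearby eigenvalues like Dyson Brownian motion, to which the theorem of Landon, Sosoe and Yau \cite{LSY} applies. Theorems \ref{thm:crit} and \ref{thm:prop} are proved in Sections \ref{sec:crit} and \ref{sec:prop}. Theorem \ref{thm:prop}(a) rests on Lloyd's observation \cite{Llo} that Cauchy disorder averages to an imaginary potential.

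\subsection*{Notation}
A Herglotz function is a holomorphic function $\phi$ on $\C_+$ with $\Im\phi\ge0$. It satisfies $|\phi'(z)|\le\Im\phi(z)/\Im z$ and $|\phi''(z)|\le2\Im\phi(z)/(\Im z)^2$. If $|z-z'|\le L\min(\Im z,\Im z')$, then
\begin{equation}\label{harnack}
\Im\phi(z')\asymp_L\Im\phi(z),\qquad|\phi(z')-\phi(z)|\le C_L\Im\phi(z).
\end{equation}
For random Herglotz functions, convergence of finite-dimensional distributions implies locally uniform convergence in distribution. It also implies vague convergence of the representing measures. For a symmetric matrix $M$ of any dimension, with resolvent $G(z)=(M-z)^{-1}$, we set
\[
\phi_M(z)=z+\frac1n\Tr G(z),\qquad D_M(z)=\frac1n\sum_j|G_{jj}(z)|^2 .
\]
By \eqref{harnack}, $D_M(z)\asymp_LD_M(z')$. Deleting $b$ rows and columns, or adding a matrix of rank $b$, changes $\Tr G(z)$ by at most $Cb/\Im z$. We call this the rank bound. An event has overwhelming probability if its complement has probability $O(n^{-p})$ for every $p$.

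\section{Truncation}\label{sec:trunc}

In the setting of Theorem \ref{thm:sine}, which we call the \emph{heavy case}, put $\rho=\sqrt{\varepsilon_n}$ and $\gamma=1/\pi$. In the setting of Theorem \ref{thm:crit}, the \emph{critical case}, put $\rho=n^{-1/3}$. Let $\nu$ be the mean measure of the points $|H_{ij}|$, $i<j$. By \eqref{tail} and Karamata's theorem, the density of $\nu/(n\rho^2)$ converges to $\gamma\theta^{-1-\alpha}$ in $C^1_{\rm loc}(0,\infty)$. Potter's bounds in the heavy case, and the hypothesis in the critical case, give
\begin{equation}\label{potter}
\nu(\theta,\infty)\le Cn\rho^2\max(\theta^{-7/2},\theta^{-2-c}),\qquad\theta>0 .
\end{equation}

Call an entry of $H$ \emph{large} if its modulus exceeds $\tau=\rho^{1/20}$. This has probability $O(\rho^{9/5}/n)$. Let $\mu$ and $\sigma^2/n$ be the mean and the variance of an entry conditioned to be small. Then $|\mu|\le C\rho^{15/8}/n$.

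In the critical case we may assume $\mu=0$. Indeed, multiplying the law of a small entry by the density $1-n\sigma^{-2}\mu(t-\mu)=1+o(1)$ centers it. The $\chi^2$ cost is $O(n\mu^2)$ per entry and $n^3\mu^2\to0$, so the law of $H$ changes by $o(1)$ in total variation. The value of $\sigma^2$ changes by $O(\sqrt n|\mu|)=o(\rho^2)$. In both cases,
\begin{equation}\label{sigma}
1-\sigma^2=\frac2n\int_{\theta>\tau}\theta^2\,d\nu+o(\rho^2)=O(\rho^{9/5}).
\end{equation}
A small entry has the form $\mu+\sigma x$. By \eqref{potter}, there is $c_0\in(0,1/6)$ such that $\rho\le n^{-c_0}$ and
\begin{equation}\label{X}
\E x=0,\quad\E x^2=\frac1n,\quad|x|\le n^{-c_0},\quad\E|\sqrt nx|^{2+c_0}\le C,\quad\kappa:=n\E x^4\le n^{-c_0}\rho^2 .
\end{equation}
In the heavy case we also take $c_0$ so small that $\rho\ge n^{-1/3+c_0}$. In the critical case $\E|\sqrt nx|^3\le C$.

Consider the graph formed by the large entries. With probability tending to one it has no loops, and its components have at most $b=b(\alpha)$ vertices. The number $N$ of isolated vertices is $n-O_\Pro(n\rho^{9/5})$. Only $O_\Pro(n\rho^{18/5})$ vertices lie in components of size at least three. In the critical case this number is zero with probability tending to one.

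Let $J$ be the all-ones matrix and $M=(H-\mu J)/\sigma$. Condition on the graph and on the entries inside its nontrivial components. After a permutation, $M$ is a \emph{bordered matrix}. This means that its diagonal consists of an $N\times N$ block $W$ followed by deterministic symmetric blocks $B_1,\dots,B_r$ of size at most $b$, and that all entries outside the $B_k$ are independent copies of $x$, up to symmetry. For a general bordered matrix we require only that $0\le n-N=o(n\rho)$ and that the $B_k$ have total size at most $n$. We put $e_0=2\sqrt{N/n}$, and
\[
\xi=-\pi\gamma\Big(\cot\frac{\pi\alpha}2+i\Big)\qquad(\xi=0\text{ if }\gamma=0).
\]

\begin{lem}\label{lem:loc}
Fix $u\in\C_+$ and let $\omega=1+\rho u$. With $\theta$ running over the moduli of the large entries above the diagonal,
\[
\sigma\Big(e_0-\frac1n\sum_k\Tr(B_k-\omega)^{-1}\Big)=2+\rho^2\xi+\frac1n\Big[\sum_\theta\frac1{\omega-\theta}-\int_{\theta>\tau}\frac{d\nu}{\omega-\theta}\Big]+o_\Pro(\rho^2).
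\]
In the heavy case the term with the bracket is also $o_\Pro(\rho^2)$.
\end{lem}

\begin{proof}
We have $\int_{\theta>\tau}(1+\theta)^2|\theta-\omega|^{-2}d\nu=O(n\rho)$. The bracket therefore has variance $O(n\rho)$, which gives the last assertion.

Components of size at least three contribute $O_\Pro(\rho^{13/5})$ to both sides. For a block $B$ of size two, let $B^\circ$ have zero diagonal and the corresponding large entry of $H$ off the diagonal. Given $\theta$, the distance $d=\|B-B^\circ\|$ satisfies $\E d^2\le C(1+\theta)^2\rho^3$. Moreover,
\[
\|(B-\omega)^{-1}-(B^\circ-\omega)^{-1}\|\le C|\theta-\omega|^{-2}(d+d^2/\rho).
\]
So replacing every $B$ by $B^\circ$ costs $O_\Pro(\rho^{5/2})$. Since $\sigma e_0=2-(1-\sigma^2)-(n-N)/n+o_\Pro(\rho^2)$, the left side of the lemma equals
\[
2-(1-\sigma^2)+\frac1n\sum_\theta\Big(\frac1{\omega-\theta}+\frac1{\omega+\theta}-2\Big)+o_\Pro(\rho^2).
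\]
The bounded terms $(\omega+\theta)^{-1}-2$ produce fluctuations of order $\rho^{9/10}n^{-1/2}=o(\rho^2)$. To compute the mean, write the summand as
\[
2\Big(\frac1\omega-1\Big)+\frac{2\theta^2}{\omega^3}+\frac{2\theta^4}{\omega^3(\omega^2-\theta^2)} .
\]
The first term contributes $o(\rho^2)$. The second cancels $1-\sigma^2$ up to $o(\rho^2)$, by \eqref{sigma}. By \eqref{potter} and the $C^1$ convergence, the third contributes $\rho^2$ times
\[
\gamma\int_0^\infty\frac{2\theta^{3-\alpha}\,d\theta}{1+i0-\theta^2}+o(1)=\xi+o(1).\qedhere
\]
\end{proof}

\section{The matrix of small entries}\label{sec:small}

\begin{prop}\label{prop:W}
Let $s_W(\zeta)=(\phi_W(e_0+\rho^2\zeta)-1)/\rho$.
\begin{enumerate}
\item[(a)] In the heavy case, $s_W(\zeta)\to\sqrt\zeta$ in probability.
\item[(b)] In the critical case, $s_W\to s_{\Ai}$ in distribution, and
\begin{equation}\label{airy}
\E|s_{\Ai}(\zeta)-\sqrt\zeta|\le C/\Im\zeta .
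\end{equation}
Also $s_W(i\log^2n)/\log n\to\sqrt i$ and $\max_j|(W-e_0-\rho^2\zeta)^{-1}_{jj}+1|\to0$ in probability.
\end{enumerate}
\end{prop}

\begin{proof}
Since $n-N=o(n\rho)$, we may rescale and assume $N=n$. Let $m=n^{-1}\Tr G$, and let $m_{sc}$ be the Stieltjes transform of the semicircle law. Then $z+m_{sc}(z)=1+\sqrt{z-2}+O(|z-2|)$. We use three known estimates, for $z$ near $2$ and $\eta=\Im z\ge cn^{-2/3}$. The first two hold with overwhelming probability.
\begin{enumerate}
\item[(i)] \cite[Theorem 2.8]{EKYY} For independent centered entries of variance $1/n$, bounded by $C/q$ with $n^c\le q\le\sqrt n$,
\[
|m-m_{sc}|\le n^{o(1)}\Big(\frac1{q^2\sqrt\eta}+\frac1{n\eta}\Big),\qquad\max_{i,j}|G_{ij}-\delta_{ij}m_{sc}|=o(1).
\]
\item[(ii)] \cite[Theorem 2.12]{BEKYY} For Wigner matrices with all moments bounded, and deterministic unit vectors $v,v'$,
\[
|\langle v,(G-m_{sc})v'\rangle|\le n^{o(1)}\big(\sqrt{\Im m_{sc}/(n\eta)}+1/(n\eta)\big).
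\]
\item[(iii)] \cite[Theorem 1.1 and Remark 1.2]{BMP} For the GOE, $\E|m-m_{sc}|\le C/(n\eta)$.
\end{enumerate}
The last assertion of (b) follows from (i). For the others, let $Y=(m-m_{sc})(2+\rho^2\zeta)/\rho$, where in the critical case we also allow $\rho=n^{-1/3}\log n$. Let $F$ be a smooth function of finitely many such $Y$, with bounded derivatives of orders one to four.

To compare two entry laws, we let each entry independently follow the first with probability $t$ and the second with probability $1-t$. Then $\frac d{dt}\E F$ is the sum over $i\le j$ of the effect of exchanging the two laws at the entry $(i,j)$. We write $\partial$ for the derivative in that entry.

\emph{Step 1.} Let $x'$ be the two-point variable with the same first three moments as $x$. Then $\E x'^4\le\E x^4$ and $|x'|\le2\sqrt\kappa$. For entries $x'$, (i) gives $|Y|\le n^{o(1)}(\kappa\rho^{-2}+(n\rho^3)^{-1})$.

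Along the interpolation between $x'$ and $x$, the entries of $G$ are bounded by (i). They stay bounded when the $(i,j)$ entry is changed by $o(1)$. Under this change $\Im G_{ii}+\Im G_{jj}=\eta(\|Ge_i\|^2+\|Ge_j\|^2)$ changes by a bounded factor. Each term of $\partial^p\Tr G$ is an entry of $G^2$ times entries of $G$, with all indices in $\{i,j\}$. Hence
\[
|\partial^pY|\le\frac{C}{n\rho^3}(\Im G_{ii}+\Im G_{jj})\le C,\qquad1\le p\le4 .
\]
Taylor's formula to fourth order gives
\[
\Big|\frac d{dt}\E F\Big|\le C\,\frac\kappa n\,\frac{n^2\,\E\Im m}{n\rho^3}+O(n^{-1})\le Cn^{-c_0}\,\E(1+|Y|).
\]
Take $F=(1+|Y|^2)^{1/2}$. Gronwall's lemma shows that $\E|Y|\le n^{o(1)}$ for all $t$. So $x$ may be replaced by $x'$ for every $F$, and (a) follows.

\emph{Step 2.} In the critical case $\sqrt nx'$ is bounded. We interpolate between $x'$ and the GOE. With $\Psi=n^{-1/3+o(1)}$, (ii) gives $\partial^pY=O(\Psi)$ and, for $i\ne j$,
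\[
\partial^3Y=-\frac{12\,m_{sc}^2}{n\rho}(G^2)_{ij}+O(\Psi^2).
\]
By (ii) applied to the constant vector, the first term sums over $i<j$ to $O(n\Psi)$. The terms of order three therefore contribute $O(n^{-3/2}(n\Psi+n^2\Psi^2))=o(1)$. The terms of order four and the diagonal entries contribute $O(\Psi)$. We may thus take $W$ to be the GOE.

For the GOE, (iii) gives the assertion at $i\log^2n$ and the tightness of $s_W$. Every subsequential limit has representing measure $\sum_j\delta_{\mathfrak a_j}$ and satisfies \eqref{airy}. That bound excludes a linear term and fixes the constant term, so the limit is \eqref{sAi}.
\end{proof}

\section{Putting back the large entries}\label{sec:add}

Let $M$ be a bordered matrix. Let $M_k$ be its corner ending with $B_k$, so that $M_0=W$. We write $\phi_k$ and $D_k$ for the corresponding functions, and $\E_k$ for the expectation given $M_k$. Fix $L\ge1$, on which all constants may depend. In this section a \emph{scale} is any pair $(\rho,\eta)$ with
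\[
\rho\to0,\qquad\kappa\le n^{-c_0}\rho^2,\qquad\eta\le L\rho^2,\qquad h:=\frac1{n\eta\rho}\le1 .
\]

Let $X$ consist of at most $b$ columns of independent copies of $x$, and let $Q(z)=z+X^TG(z)X$ for a fixed resolvent $G$. Then $\E Q=\phi I$. For symmetric $T$, each entry of $X^TTX$ has variance at most $C(n^{-2}\|T\|_{\HS}^2+\kappa n^{-1}\sum_j|T_{jj}|^2)$. Taking $T=G$ and $T=G^2$ gives
\begin{equation}\label{quad}
\E\|Q-\phi\|^2+(\Im z)^2\,\E\|Q'-\phi'\|^2\le C\Big(\frac{\Im\phi}{n\Im z}+\kappa D\Big).
\end{equation}

\subsection{Bounding the diagonal of the resolvent}
Individual entries $G_{jj}$ can be as large as $1/\rho$. We show that $D$ is nevertheless small. Let $\tilde\eta=\eta\log^2n$. Say that a matrix is \emph{thick} at $z$ if
\[
\mathcal N:=\tilde\eta\,\Im\Tr G(\Re z+i\tilde\eta)\ge\log^2n+\frac1{h\log n}.
\]
Say that $\omega$ is \emph{admissible} if $|\omega-1|\le\frac12$, $0\le\Im\omega\le L\rho$ and $\sum_k\|(B_k-\omega-i\rho)^{-1}\|^2\le n$.

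\begin{lem}\label{lem:diag}
Let $\omega$ be admissible and $\eta/L\le\Im z\le L\eta$. Let $\Omega$ be the event that $|\phi_k(z)-\omega|\le L\rho$ and that $M_k$ is thick at $z$. Then $\E[D_k(z)\indi_\Omega]\le C\log^{10}n$. The same holds for $M_k+\mu'J$ if $|\mu'|\le1/n$.
\end{lem}

\begin{proof}
We first record a small ball estimate. For a fixed real matrix $A$ and a fixed vector $v$, a column $X_1$ of $X$ satisfies
\begin{equation}\label{ball}
\Pro\big(\|AX_1-v\|<c\|A\|_{\HS}/\sqrt n\big)\le C\exp(-c\|A\|^2_{\HS}/\|A\|^2).
\end{equation}
For bounded $\sqrt nx$ this is \cite[Corollary 2.4]{RV}. In general, condition on the set of coordinates where $\sqrt n|x|$ is below a large constant, and on the values of the other coordinates. By \eqref{X} the remaining variables have variance at least $1/(2n)$. By Chernoff's bound, their columns carry a quarter of $\|A\|^2_{\HS}$, outside an event of the stated probability. This proves \eqref{ball}.

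Apply \eqref{ball} after projecting away the other columns of $AX$. This bounds from below the distance of each column of $AX$ to the span of the others. Hence $X^TA^TAX\ge c\|A\|_{\HS}^2/n$, with an exceptional probability of the same form.

Now condition on the diagonal of $W$, and regard each of its entries as a block. With $R_B=(B-\omega-i\rho)^{-1}$, we have $\sum_B\|R_B\|^2\le Cn$. For a minor obtained by deleting $p$ blocks, let $\Omega_p$ be the event
\[
|\phi(z)-\omega|\le(L+Cp)\rho,\qquad\mathcal N\ge\log^2n+(h\log n)^{-1}-Cp .
\]
By the rank bound, $\Omega_p$ implies $\Omega_{p+1}$ after any further deletion. Let $f_p$ be the maximum of $\E[D(z)\indi_{\Omega_p}]$ over these minors.

Schur's formula gives $G_{BB}=(B-Q_B)^{-1}$, where $Q_B$ is built from the resolvent $G^{(B)}$ of the minor without $B$. Take $A^2=\Im G^{(B)}(\Re z+i\tilde\eta)$. Then $\|A\|^2\le1/\tilde\eta$, $\|A\|_{\HS}^2=\mathcal N/\tilde\eta$ and $\Im G^{(B)}(z)\ge cA^2/\log^2n$. So on $\Omega_{p+1}$ we have $\Im Q_B\ge c\rho/\log^5n$ with overwhelming probability. The resolvent identity then yields
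\[
\|G_{BB}\|\le\|R_B\|\big(1+C\rho^{-1}\log^5n\,\|Q_B-\omega-i\rho\|\big).
\]
Square, sum over $B$ and use \eqref{quad}. We obtain $f_p\le C\log^{10}n\,(1+n^{-c_0}f_{p+1})$. Since trivially $f_p\le Cn^2$, a bounded number of iterations proves the lemma.

Adding $\mu'J$ shifts each column of $X$ by a vector of norm $O(n^{-1/2})$. This is allowed in \eqref{ball}, and it changes $Q_B$ by $O(h\rho)$ in $L^2$. The proof is otherwise the same.
\end{proof}

\subsection{Adding one block}
A \emph{path} with parameter $\omega$ is a sequence
\[
z_k=z_{k-1}-\frac1n\Tr R_k,\qquad R_k=(B_k-\omega)^{-1},
\]
such that $0\le\Im\omega\le L\rho$, $\|R_k\|\le L/\rho$ and $\eta/L\le\Im z_k\le L\eta$. It may start at any time $k_0$, and then $z_{k_0}$ and $\omega$ may depend on $M_{k_0}$. Along a path we set
\begin{gather*}
\omega_k=\phi_k(z_k),\qquad\Lambda_k=\frac{|\omega_k-\omega|}\rho,\qquad I_k=\frac{\Im\omega_k}\rho,\qquad v_k=h\rho^2\|R_k\|^2,\\
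d_k=\kappa\rho^{-2}D_k(z_k),\qquad\beta_k=\sqrt{hI_k+d_k},\qquad\Theta_k=(\Lambda_k+\beta_k)(\Lambda_k+\beta_k+I_k).
\end{gather*}
Let $Q_k$ be the matrix $Q$ built from $M_{k-1}$ and the entries joining it to $B_k$.

\begin{lem}\label{lem:step}
On $\{\Lambda_{k-1}\le L\}$, the increment $\Delta_k=(\omega_k-\omega_{k-1})/\rho$ satisfies
\[
|\Delta_k|\le Ch,\qquad|\E_{k-1}\Delta_k|\le Cv_k\Theta_{k-1},\qquad\E_{k-1}|\Delta_k|^2\le Chv_k\Theta_{k-1}.
\]
Moreover, $\E_{k-1}\|Q_k(z_k)-\omega\|^2\le C\rho^2(\Lambda_{k-1}+\beta_{k-1})^2$.
\end{lem}

\begin{proof}
We drop the indices, and evaluate $\phi=\phi_{k-1}$ and $Q=Q_k$ at $z_k$. Since $|z_k-z_{k-1}|\le Ch\eta$, we have $|\phi(z_k)-\phi(z_{k-1})|\le C\rho hI\le C\rho\beta$. With the rank bound this gives $|\Delta|\le Ch$. With \eqref{quad} it gives the last assertion, and also
\[
\E\|Q'-\phi'\|^2\le C\rho^2\beta^2/\eta^2,\qquad\E\|Q'\|^2\le C\rho^2(I+\beta)^2/\eta^2.
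\]
Schur's formula reads $\phi_k-\phi_{k-1}=n^{-1}\Tr[(B-Q)^{-1}Q']$. Taylor's formula gives $\phi(z_k)-\phi(z_{k-1})=-n^{-1}\phi'\Tr R+O(\rho vhI)$. Therefore
\begin{equation}\label{step}
\Delta=\frac1{n\rho}\Tr[R(Q'-\phi')]+\frac1{n\rho}\Tr\big[((B-Q)^{-1}-R)Q'\big]+O(v\beta^2).
\end{equation}
The first term is centered, with variance at most $Chv\beta^2$. The trace in the second term is at most
\[
C\|R\|^2\|Q-\omega\|\big(\|Q'\|+\|Q-\omega\|/\eta\big).
\]
If $\|R\|\|Q-\omega\|\le1/2$, this follows from the resolvent expansion. Otherwise we bound $\Tr[(B-Q)^{-1}Q']$ by $C/\eta$, using the rank bound, and $\Tr RQ'$ by $b\|R\|\|Q'\|$.

By Cauchy--Schwarz, the sum $\Delta''$ of the last two terms in \eqref{step} satisfies $\E|\Delta''|\le Cv\Theta$. This bounds $\E\Delta$. Finally, $|\Delta|\le Ch$ implies $|\Delta|^2\le|\Delta-\Delta''|^2+Ch|\Delta''|$.
\end{proof}

\section{Wigner matrices when $2<\alpha<10/3$}\label{sec:sine}

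Here $\rho=\sqrt{\varepsilon_n}$. Fix the number $t$ of Theorem \ref{thm:sine}, and put
\[
u=\sqrt{t-\xi},\qquad\omega=1+\rho u,\qquad E=(2+\rho^2t)/\sigma,\qquad c_1=c_0/4 .
\]
Thus $\Im u=\pi\varrho(t)$. From now on the letter $t$ is free again.

\subsection{The local law}

\begin{prop}\label{prop:local}
Let $\widetilde M$ be $H/\sigma$, or a corner of it of size $n-o(n\rho^2)$. For every $c\in(0,c_1)$,
\[
\sup_{|\zeta|\le n^{c_1},\ \Im\zeta\ge n^c}\ \frac1\rho\Big|\phi_{\widetilde M}\Big(E+\frac\zeta{n\rho}\Big)-\omega\Big|\longrightarrow0\quad\text{in probability}.
\]
At any deterministic point of this domain, $\kappa\rho^{-2}D_{\widetilde M}\le n^{-c_0/2}$ with probability tending to one.
\end{prop}

\begin{proof}
Passing to such a corner does not affect Lemma \ref{lem:loc}. By the rank bound, it suffices to prove the first assertion for the bordered matrix $M$. The second then follows from Lemma \ref{lem:diag}.

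The sum in Lemma \ref{lem:loc} is a Herglotz function of $\omega$. We may therefore condition on blocks for which
\begin{equation}\label{total}
\frac1n\sum_k\Tr(B_k-\hat\omega)^{-1}=e_0-E+\rho^2u^2+o(\rho^2)\quad\text{uniformly for }|\hat\omega-\omega|\le\tfrac12\Im\omega .
\end{equation}
Taking imaginary parts gives $\sum_k\|R_k\|^2=O(n\rho)$, where $R_k=(B_k-\omega)^{-1}$. So $\omega$ is admissible.

Cover the domain by $O(n^{c_1})$ discs of the form $|z-z_r|\le\Im z_r/10$, and fix one center $z_r$. Define $z_k$ backwards by $z_{k-1}=z_k+n^{-1}\Tr R_k$, and let $\eta_k=\Im z_k$. Then $z_0=e_0+\rho^2u^2+o(\rho^2)$ and
\begin{equation}\label{height}
\eta_{k-1}-\eta_k=n^{-1}\Im\omega\,\|R_k\|_{\HS}^2=o(\eta_k).
\end{equation}
Fix a small $\vartheta>0$. Choose times $0=k_0<k_1<\dots<k_\ell=r$, with $\ell=O(\log n)$, such that $\eta_{k_1}\in[\vartheta\rho^2,3\vartheta\rho^2]$ and $\eta_{k_{j+1}}/\eta_{k_j}\in[\frac13,\frac12]$ for $j\ge1$. Let $\cD_j$ be the disc with center $z_{k_j}$ and radius $r_j$, where $r_0=\eta_{k_1}/5$ and $r_j=\eta_{k_j}/10$ for $j\ge1$. Note that $r_{j+1}\le r_j/2$. Put
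\[
\delta_j=\rho^{-1}\sup_{\cD_j}|\phi_{k_j}-\omega| .
\]
By Proposition \ref{prop:W}(a), with probability tending to one, $\delta_0\le C\vartheta$ for all centers at once. We claim that, outside an event of probability $O(n^{-c_0/2})$,
\begin{equation}\label{induct}
\delta_j\le\delta_*\quad\Longrightarrow\quad\delta_{j+1}\le\delta_j+C_\vartheta\log^{-2}n\qquad\text{for all }j,
\end{equation}
where $\delta_*>0$ does not depend on $\vartheta$. This gives $\delta_\ell\le C\vartheta+o(1)$, and a union bound over the centers finishes the proof.

To prove \eqref{induct}, use the scale $(\rho,\eta_{k_{j+1}})$, for which $h\le n^{-c}$. From a point $\hat z\in\cD_j$, start at time $k_j$ the path $(\hat z_k)$ with parameter $\hat\omega=\phi_{k_j}(\hat z)$. By \eqref{height},
\[
n^{-1}|\Tr(B_k-\hat\omega)^{-1}-\Tr R_k|\le C\delta_j(\eta_{k-1}-\eta_k).
\]
For $j\ge1$ we sum this from $k_j$ to $k$. For $j=0$ we sum it from $k$ to $r$ and use \eqref{total}. In both cases,
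\begin{equation}\label{near}
|(\hat z_k-z_k)-(\hat z-z_{k_j})|\le(C\delta_j+o(1))\eta_k,\qquad k_j\le k\le k_{j+1}.
\end{equation}
For small $\delta_*$ we get $|\hat z_k-z_k|\le\eta_k/2$. So $(\hat z_k)$ is a path with $L=L(\vartheta)$. It starts with $\Lambda_{k_j}=0$, and $\sum v_k\le C_\vartheta$ by \eqref{height}.

Stop the path when $\Lambda_k>1/\log n$. Before that time, \eqref{harnack} shows that the event of Lemma \ref{lem:diag} holds at the deterministic point $z_k$, with a larger $L$, and that $D_k(\hat z_k)\le CD_k(z_k)$. The weights $v_k$ for $\hat\omega$ and for $\omega$ are comparable. Markov's inequality therefore gives $\sum v_kd_{k-1}\le n^{-c_0/3}$ up to the stopping time. This holds for all $j$ and all $\hat z$ at once, outside an event of probability $O(n^{-c_0/2})$.

On the complement, $\sum v_k(\beta_{k-1}+\beta_{k-1}^2)$ is bounded by a negative power of $n$. The martingale part of $\sum\Delta_k$ has increments $O(h)$ and predictable variance $O(h)$, by Lemma \ref{lem:step}. By Freedman's inequality \cite{Fre}, it stays below $\log^{-2}n$, apart from an event of superpolynomially small probability. Since $\Theta\le C(\Lambda+\beta+\beta^2)$, Gronwall's lemma gives $\Lambda_k\le C_\vartheta\log^{-2}n$ throughout. Writing $\Psi(\hat z)=\hat z_{k_{j+1}}$, we have shown that
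\[
|\phi_{k_{j+1}}(\Psi(\hat z))-\phi_{k_j}(\hat z)|\le C_\vartheta\,\rho\log^{-2}n .
\]
Impose this on a net of mesh $r_j\log^{-2}n$. The difference on the left is holomorphic on $\cD_j$, and it is $O(\rho)$ there by \eqref{harnack}. So the bound extends to the concentric disc of radius $\frac34r_j$. By \eqref{near} and Rouch\'e's theorem, the image of that disc under $\Psi$ contains $\cD_{j+1}$. This proves \eqref{induct}.
\end{proof}

\subsection{Planting near-critical entries}
Set
\[
y=n^c,\qquad w=y^{40},\qquad m=\lfloor y^2w^2\rfloor,\qquad K=m^{20},
\]
with $c>0$ so small that $K^{100}\le n^{c_1}$. All estimates in this subsection hold with probability tending to one.

The number of pairs $i<j$ with $|H_{ij}|/\sigma\in\Re\omega+\rho[w,2w]$ is binomial, with mean of order $n\rho^3w\gg m^2$. Adding $m$ to it changes its law by $o(1)$ in total variation. Also, $m$ random pairs are disjoint with probability tending to one. By permutation invariance, we may therefore replace $H$ by the matrix $H^+$ in which the entries $(n-2l+1,n-2l+2)$, $l\le m$, are conditioned to lie in this window. The other entries of the last $2m$ rows are then small. Let $\widetilde M$ be the corner of $H^+/\sigma$ of size $n-2m$. Proposition \ref{prop:local} holds both for $\widetilde M$ and for $H^+/\sigma$.

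We use the variable $\zeta=n\rho(z-E)$. Let $s$ and $s^+$ be the functions $(\phi-\Re\omega)/\rho$ of these two matrices. Let $x_j$ be the eigenvalues of $\widetilde M$ in this variable, with eigenvectors $\mathbf u_j$. Since $\Im s(it)=\Im u+o(1)$ for $y\le t\le n^{c_1}$, the number of $x_j$ in $[-t,t]$ is of order $t$ for $Cy\le t\le K$. Put
\[
S_0=\diag(x_j:|x_j|\le K),\qquad s_{\rm far}(\zeta)=s(\zeta)-\Tr(S_0-\zeta)^{-1}.
\]
The dimension of $S_0$ is $N'\asymp K$. On $|\zeta|\le K/2$ we have $s_{\rm far}'=O(1/K)$ and $s_{\rm far}=O(1)$.

Let $b_1,\dots,b_{2m}$ be the numbers $(\pm\theta-\Re\omega)/\rho-s_{\rm far}(0)$, where $\theta$ runs over the planted entries of $H^+/\sigma$. Half of them are of order $w$, and the others are of order $-1/\rho$.

\begin{lem}\label{lem:plant}
One can couple $H^+$ with independent standard Gaussian vectors $g_l\in\R^{N'}$, independent of $\widetilde M$ and of the $b_l$, so that $S_1=S_0-\sum_{l\le2m}g_lg_l^T/b_l$ satisfies
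\[
\Im s^+(\zeta)=\Im\Tr(S_1-\zeta)^{-1}+O(m^{-4})\qquad\text{for }|\zeta|\le m,\ \Im\zeta\ge y^{-4}.
\]
\end{lem}

\begin{proof}
We work on $\{|\zeta|\le2m,\ \Im\zeta\ge y^{-4}/2\}$. By Schur's formula, $s^+=s-\partial_\zeta\log\det P$, where
\[
\rho P=B-z-(X+\sigma^{-1}\mu J)^TG(z)(X+\sigma^{-1}\mu J).
\]
Here $B$ is the last $2m\times2m$ corner, $G$ is the resolvent of $\widetilde M$, and $X$ consists of independent copies of $x$. Let $g$ be the $N'\times2m$ matrix with rows $\sqrt n\,\mathbf u_j^TX$, $|x_j|\le K$. These eigenvalues contribute $g^T(S_0-\zeta)^{-1}g$ to $X^TGX/\rho$.

The remaining part of $G$ has diagonal entries bounded by a constant times those of $G$ at $\zeta=iK$. By the variance bound before \eqref{quad}, its contribution to each entry of $P$ has variance $O(K^{-1}+n^{-c_0/2})$. The unplanted entries of $B$ and the terms with $\mu$ contribute $O(n^{-1/6}+y^4\rho)$ in $L^2$. Cauchy's formula makes these bounds uniform in $\zeta$. For the first one we apply it on $|\zeta|=K/2$, and for the second we can afford a power of $m$.

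Next, $\mathbf u_j(p)^2\le2K(n\rho)^{-1}\Im G_{pp}$ at $\zeta=iK$. Hence $n^2\,\E x^4\,\|\mathbf u_j\|_4^4\le CK^2n^{-c_0/2}$. Each column of $g$ has identity covariance. It is a sum of independent centered vectors whose third absolute moments add up to some $\beta\le CK^{5/2}n^{-c_1}$. Yurinskii's coupling \cite[Chapter 10]{Pol} places such a sum within $3\delta$ of a standard Gaussian vector, except with probability $Cp(1+|\log p|)$, where $p=\beta N'\delta^{-3}$. We take $\delta=K^{-3}$ and replace $g$ by a Gaussian matrix. After a fixed rotation in each planted pair,
\[
P=P_1+O(m^2K^{-1/2}),\qquad P_1=\diag(b_l)-g^T(S_0-\zeta)^{-1}g .
\]

At least $4m$ of the $x_j$ lie in $[-Cm,Cm]$. The corresponding rows of $g$ have smallest singular value at least $c\sqrt m$. Thus $-\Im P_1\ge cy^{-4}/m$, and $\|P_1^{-1}\|\le m^2$. It follows that $\log\det(P_1^{-1}P)=O(m^{-5})$, and its derivative is $O(m^{-4})$ on the smaller domain. To conclude, note that $\det(S_1-\zeta)=\det(S_0-\zeta)\det P_1/\prod_l b_l$ and $\Im s_{\rm far}=O(m/K)$.
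\end{proof}

\subsection{Proof of Theorem \ref{thm:sine}}
Let $\cG$ be an $N'\times N'$ GOE matrix with off-diagonal variance one, and put
\[
S_2=S_0-\sum_lb_l^{-1}I+\Big(\sum_lb_l^{-2}\Big)^{1/2}\cG .
\]
We first show that $H^+$ and $S_2$ have the same local statistics at $\zeta=0$. For $\psi\in C_c^\infty(\R)$ and a symmetric matrix $S$, let
\[
Y(S)=\frac1\pi\int\psi(t)\Im\Tr(S-t-iy^{-4})^{-1}dt,\qquad Z(S)=\sum_{1\le2^j\le K}\Im\Tr(S-i2^j)^{-1}.
\]
Then $|Y(S)-\Tr\psi(S)|\le Cy^{-4}Z(S)$. The local law gives $\Im s^+(it)\le C(1+y/t)$ for $t\le K$. Use Lemma \ref{lem:plant} for $2^j\le m$ and the rank bound for $2^j>m$. We find $Z(S_1)\le Cy$. Moreover, $Y(S_1)$ differs by $o_\Pro(1)$ from the linear statistic of $\psi$ for the rescaled eigenvalues of $H^+$.

Let $F_0:\R\to[0,1]$ be smooth with bounded derivatives. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $F(S)=F_0(Y(S))\chi(Z(S)/y^2)$. We replace the matrices $A=-g_lg_l^T/b_l$, one at a time, by independent matrices $A'=-(I+\cG_l)/b_l$. The entries of $A$ and $A'$ have the same means and covariances. We claim that, for every fixed $S$ of dimension $N'$,
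\begin{equation}\label{swap}
\E F(S+A')\ge\E F(S+A)-Cy^{36}w^{-3}.
\end{equation}

If $Z(S)>3y^2$, then $F(S+A)=0$ by the rank bound, and \eqref{swap} is clear. Otherwise $\Gamma=|S-i|^{-1}$ has trace $O(y^2)$. Write $\|A\|_\Gamma=\|\Gamma^{1/2}A\Gamma^{1/2}\|_{\HS}$. Each resolvent entering $F$ has the form $\Gamma^{1/2}T\Gamma^{1/2}$ with $\|T\|\le Cy^4$. This persists on the segment from $S$ to $S+A$ if $\|A\|_\Gamma\le y^{-10}$. The $p$-th derivative of $F$ along that segment is therefore $O((y^{10}\|A\|_\Gamma)^p)$ for $p\le3$. So $F(S+A)$ differs from its Taylor polynomial of degree two by $O(y^{30}\|A\|_\Gamma^3)$. This remains true for $\|A\|_\Gamma>y^{-10}$, because $F$ is bounded. The same applies to $A'$. Since $\E\|A\|_\Gamma^3+\E\|A'\|_\Gamma^3\le C(\Tr\Gamma/w)^3$, \eqref{swap} follows.

Summing over $l$ gives $\E F(S_2)\ge\E F(S_1)-O(y^{-2})$. Apply this to $F_0$ and to $1-F_0$. We conclude that $Z(S_2)\le2y^2$ with probability tending to one, and that
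\[
\E F_0(\Tr\psi(S_2))-\E F_0(Y(S_1))\to0 .
\]

It remains to treat $S_2$. We use \cite[Theorem 2.2]{LSY}, which states the following. Let $S$ be deterministic, of dimension $N'$, with polynomially bounded norm and normalized Stieltjes transform $m_S$. Suppose that $\Im m_S\asymp1$ for $|\Re z|\le\eta^*$ and $\eta_*\le\Im z\le10$. Suppose also that, for some $\delta>0$,
\[
\eta_*\ge N'^{\delta-1},\qquad\eta^*\le N'^{-\delta},\qquad N'^\delta\eta_*\le t\le N'^{-\delta}(\eta^*)^2 .
\]
Let $\varrho_t$ be the density of the free convolution of the spectral measure of $S$ with the semicircle law of variance $t$. Then, at any $|E'|\le\eta^*/2$, the correlation functions of $S+\sqrt{t/N'}\,\cG$, rescaled by $N'\varrho_t(E')$, converge to those of $\mathrm{Sine}_1$.

Condition on $\widetilde M$ and the $b_l$, and take
\[
S=\frac{S_0}{N'},\qquad\eta_*=\frac y{N'},\qquad\eta^*=N'^{-1/4},\qquad t=\frac1{N'}\sum_lb_l^{-2}\asymp\frac{y^2}{N'},\qquad E'=\frac1{N'}\sum_lb_l^{-1}.
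\]
For $|N'z|\le K/2$ and $\Im z\ge\eta_*$ we have $\Im m_S(z)=\Im u+o(1)+O(\Im z)$. Together with \eqref{harnack}, this verifies the hypotheses.

By \cite{Bia}, $\pi t\varrho_t(E')=\inf\{\eta>0:t\Im m_S(E''+i\eta)\le\eta\}$ for some real $E''$ with $|E''-E'|\le\sqrt t$. Hence $\pi\varrho_t(E')\to\Im u$. Since $\mathrm{Sine}_1$ is determined by its correlation functions, the eigenvalues of $S_2$, multiplied by $\Im u/\pi$, converge to $\mathrm{Sine}_1$. As $\sigma\to1$, Theorem \ref{thm:sine} follows.\qed

\section{Wigner matrices when $\alpha\ge10/3$}\label{sec:crit}

Here $\rho=n^{-1/3}$. We consider bordered matrices in which each block has at most one eigenvalue above $1/2$. Let $\mathbf w^{(n)}$ be the family of numbers $(\theta-1)/\rho$, where $\theta$ runs over all eigenvalues of all blocks. We write $\mathbf w^{(n)}\to\mathbf w$ when the finite measures $\sum_w(1+w^2)^{-1}\delta_w$ converge weakly.

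\subsection{Finitely many blocks}

\begin{lem}\label{lem:finite}
If $r$ is bounded and $\mathbf w^{(n)}\to\mathbf w$, then $(\phi_M(e_0+\rho^2\zeta)-1)/\rho\to s_{\mathbf w}(\zeta)$ in distribution.
\end{lem}

\begin{proof}
Let $e_0+\rho^2x_j$ and $\mathbf u_j$ be the eigenvalues and eigenvectors of $W$. Let $X$ join $W$ to all the blocks, and let $g_j=\sqrt nX^T\mathbf u_j$. Then
\[
\cQ_n(\zeta):=\frac{Q(e_0+\rho^2\zeta)-1}\rho=s_W(\zeta)I+\sum_j\frac{g_jg_j^T-I}{x_j-\zeta}.
\]
Fix $K$. The eigenvalues with $|x_j|\le K$ contribute at most $C_K\Im G_{pp}=o(1)$ to $G_{pp}$, by Proposition \ref{prop:W}(b). For the same reason their eigenvectors tend to zero in the sup norm. Given $W$, the corresponding $g_j$ thus converge to independent standard Gaussian vectors.

The rest of the sum has conditional variance at most $C\Im s_W(iK)/K+o(1)$, by the variance bound before \eqref{quad}. This is small for large $K$, by \eqref{airy}. Hence $\cQ_n$ converges, jointly with $s_W$, to a matrix of the form $\cQ$ in \eqref{sw}. Its law is invariant under rotations, and its imaginary part is positive definite.

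By Schur's formula, the function in the lemma is $s_W-\partial_\zeta\log\det((B-1)/\rho-\cQ_n)$, where $B$ is the corner containing the blocks. Up to a deterministic rotation, $(B-1)/\rho=\diag\mathbf w^{(n)}+O_\Pro(n^{-1/6})$. Divide each row with $|w|\to\infty$ by its $w$. The determinant then converges to the one in \eqref{sw}, which has no zero in $\C_+$.
\end{proof}

\subsection{Infinitely many blocks}
We need two consequences of Lemma \ref{lem:step}. They hold at any scale $(\rho,\eta)$.

\begin{lem}\label{lem:path}
Consider a deterministic path started at time $k_0$, with admissible parameter and $V=\sum_{k>k_0}v_k\le L$. Let $T$ be the first $k\ge k_0$ such that $\Lambda_k>L$, or $M_k$ is not thick at $z_k$, or $k=r$. Then
\begin{equation}\label{smallV}
\E\max_{k\le T}|\omega_k-\omega_{k_0}|\le C\rho\sqrt V .
\end{equation}
With $\Phi_k=\Lambda_k^2+hI_k$ and $0<t\le1$, we also have
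\begin{equation}\label{smallPhi}
\Pro\Big(\max_{k_0\le k\le T}\Phi_k+\max_{k_0<k\le T}h\|R_k\|^2\|Q_k(z_k)-\omega\|^2>t\Big)\le\frac Ct\big(\E\min(\Phi_{k_0},1)+o(1)\big).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:diag}, $\E[d_k\indi_{k<T}]=o(1)$ uniformly in $k$. Since $\Theta_k\le C(1+d_k)$ for $k<T$, \eqref{smallV} follows from Lemma \ref{lem:step} and Doob's inequality. For $k\le T$, the same lemma gives
\[
\E_{k-1}\Phi_k-\Phi_{k-1}\le Cv_k(\Lambda_{k-1}+h)\Theta_{k-1}\le Cv_k(\Phi_{k-1}+d_{k-1}).
\]
The right side also bounds $h\|R_k\|^2\,\E_{k-1}\|Q_k(z_k)-\omega\|^2$. Restrict to $\{\Phi_{k_0}\le1\}$. Gronwall's lemma, optional stopping and Markov's inequality give \eqref{smallPhi}.
\end{proof}

Order the blocks by the distance from their spectrum to $1$. Define
\[
e_k=e_0-\rho^2\sum_{w\text{ from }B_1,\dots,B_k}\frac w{1+w^2},\qquad s_k(\zeta)=\frac{\phi_k(e_k+\rho^2\zeta)-1}\rho .
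\]
For a finite family $\mathbf w$, put $\hat s_{\mathbf w}(\zeta)=s_{\mathbf w}\big(\zeta-\sum_w w/(1+w^2)\big)$.

\begin{prop}\label{prop:inf}
Let $\sum_w(1+w^2)^{-1}<\infty$. As $K\to\infty$, $\hat s_{\mathbf w\cap[-K,K]}$ converges in distribution to a limit $\hat s_{\mathbf w}$, whose law is continuous in $\mathbf w$. If $\mathbf w^{(n)}\to\mathbf w$, then $s_r\to\hat s_{\mathbf w}$ in distribution.
\end{prop}

\begin{proof}
Suppose that $\mathbf w^{(n)}\to\mathbf w$, and let $U$ bound the sums $\sum(1+w^2)^{-1}$.

\emph{Step 1: thickness and tightness.} For large $A$, use the scale $(A\rho,A^2\rho^2)$. Consider the path with parameter $1+iA\rho$ started at $z_0=e_0+iA^2\rho^2$. It has $V\le U/A$. Since
\[
\Big|\frac1{w-iA}-\frac w{1+w^2}\Big|\le\frac A{1+w^2},
\]
we have $z_k=e_k+\rho^2(iA^2+O(AU))$. So $L$ can be taken to be an absolute constant. By Proposition \ref{prop:W}(b), $\omega_0=1+A\rho(\sqrt i+o_\Pro(1))$ as $n\to\infty$ and then $A\to\infty$. The same holds for $A=\log n$.

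Take first $A=\log n$. As long as $|\omega_k-\omega_0|\le A\rho/10$, we have $\Im z_k\Im\Tr(M_k-z_k)^{-1}\ge c\log^3n$, so $M_k$ is thick at $z_k$. By \eqref{smallV}, this holds for all $k$ with probability tending to one. By \eqref{harnack}, every $M_k$ is then thick at all points within $O(\rho^2)$ of $e_k$, for every scale with constant $A$.

We may now apply \eqref{smallV} with a large constant $A$. Together with \eqref{harnack}, it shows that $\max_k|s_k(\zeta)|$ is tight for each $\zeta\in\C_+$.

\emph{Step 2: the distant blocks.} Fix $\zeta$ and a large $K$ with $\pm K\notin\mathbf w$. Let $k_0$ be the number of blocks having some $|w|\le K$. By Lemma \ref{lem:finite}, $s_{k_0}\to\hat s_{\mathbf w\cap[-K,K]}$. At the scale $(\rho,\rho^2)$, start the path with parameter $1$ from $z_{k_0}=e_{k_0}+\rho^2\zeta$. It satisfies
\[
V\le V_K:=\sum_{w\in\mathbf w^{(n)},\,|w|>K}w^{-2},\qquad z_k=e_k+\rho^2(\zeta+O(V_K)),
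\]
and $\lim_K\limsup_nV_K=0$. By Step 1, $T=r$ with probability as close to one as we wish, for a value of $L$ that does not depend on $K$. So \eqref{smallV} shows that $s_r(\zeta)-s_{k_0}(\zeta)\to0$ in probability, as $n\to\infty$ and then $K\to\infty$. Since $s_r$ is tight, $s_r$ and $\hat s_{\mathbf w\cap[-K,K]}$ converge to a common limit.

\emph{Step 3.} Every $\mathbf w$ arises in this way. Take $N=n$, $x=\pm n^{-1/2}$ with equal probabilities, and one scalar block $1+\rho w$ for each $w\in\mathbf w$ with $|w|\le\log n$. We call this the \emph{sign model}. Finally, let $\mathbf w^p\to\mathbf w$. Apply Step 2 to the sign model of $\mathbf w^{p(n)}$, with $p(n)\to\infty$ slowly. This gives the continuity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}
Let $\mathbf w$ be Poisson with intensity $\gamma$. The limit $\Sigma=\lim_K\sum_{|w|\le K}w/(1+w^2)$ exists almost surely and in $L^2$. By Proposition \ref{prop:inf}, $s_{\mathbf w\cap[-K,K]}$ converges in distribution to
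\[
s^\gamma(\zeta):=\hat s_{\mathbf w}(\zeta+\Sigma).
\]
Its representing measure is a vague limit of point measures. This is $\Xi_\gamma$.

For the matrix $H$, the points $(\theta-1)/\rho$ given by the large entries converge to $\mathbf w$. The expected sum of $(1+w^2)^{-1}$ over the points $(\pm\theta-1)/\rho$ outside $[-K,K]$ is $O(1/K)+o(1)$. The comparison of $B$ with $B^\circ$ in Lemma \ref{lem:loc} then shows that $\mathbf w^{(n)}\to\mathbf w$ in distribution.

Take real parts in that lemma, with $u=i$. Here $\Re\xi=\pi\gamma/\sqrt3$. After division by $n\rho^2$, the part of the bracket with $|w|>K$ has variance $O(1/K)+o(1)$. We obtain, jointly with $\mathbf w^{(n)}\to\mathbf w$,
\[
n^{2/3}(\sigma e_r-2)\longrightarrow\pi\gamma/\sqrt3-\Sigma .
\]
Use Skorokhod's representation, condition on the blocks, and apply Proposition \ref{prop:inf}. Since $H=\sigma M$, the theorem follows.\qed

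\section{The critical process}\label{sec:prop}

We now prove Theorem \ref{thm:prop}. Part (c) follows from the continuity in Proposition \ref{prop:inf}, because $\mathbf w\to\emptyset$ and $\Sigma\to0$ in probability as $\gamma\to0$.

\subsection{Proof of (a)}
For $L>0$, let $F(s)=iL+L^2/(s+iL)$. This function is bounded and $1$-Lipschitz on the closed upper half-plane, and maps it into itself. It tends to $s$ as $L\to\infty$. We first show that
\begin{equation}\label{lloyd}
\E F(s^\gamma(\zeta))=\E F(s_{\Ai}(\zeta+i\pi\gamma)).
\end{equation}

Use the sign model with one block for each point of a Poisson process of finite intensity $\gamma K^2(K^2+w^2)^{-1}dw$. Let $s(\zeta)=(\phi_M(2+\rho^2\zeta)-1)/\rho$. This Poisson process is a thinning of $\mathbf w$, and its sum of $w/(1+w^2)$ tends to $\Sigma$ in $L^2$. So $s\to s^\gamma$ as $n\to\infty$ and then $K\to\infty$.

One more block at $w$ changes $s$ into $s+q'/(w-q)$, where $q=(Q-1)/\rho$ is a Herglotz function of $\zeta$. Given $M$, and for fixed $\zeta$,
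\[
\E q'=s',\qquad\E|q-s|^2\le C\Im s,\qquad\E|q'|^2\le C(\Im s)^2 .
\]
As a function of $w$, the new value is bounded and holomorphic in the lower half-plane. Its imaginary part is nonnegative on $\R$, and hence in that half-plane. Differentiating the Poisson law in $\gamma$, and then applying the Poisson integral formula, we get
\[
\partial_\gamma\E F(s)=\pi K\,\E\Big[F\Big(s+\frac{q'}{-iK-q}\Big)-F(s)\Big].
\]
The bracket multiplied by $K$ is at most $L|q'|/|s+iL|$ in modulus, so it is bounded in $L^2$. It equals $iF'(s)q'+o_\Pro(1)$ as $n\to\infty$ and then $K\to\infty$. Hence $\varphi(\gamma,\zeta)=\E F(s^\gamma(\zeta))$ satisfies $\partial_\gamma\varphi=i\pi\partial_\zeta\varphi$ in integrated form. It follows that $\varphi(t,\zeta+i\pi(\gamma-t))$ does not depend on $t\in[0,\gamma]$. This is \eqref{lloyd}.

Now let $L\to\infty$. Fatou's lemma gives
\[
0\le\E\Im s^\gamma(\zeta)\le\E\Im s_{\Ai}(\zeta+i\pi\gamma).
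\]
By \eqref{harnack}, the differences $s^\gamma(\zeta)-s^\gamma(\zeta')$ are then integrable. Subtract \eqref{lloyd} at $\zeta$ and $\zeta'$ and use dominated convergence. This shows that the gap in the second inequality does not depend on $\zeta$. The right side tends to zero as $\Re\zeta\to+\infty$, so the gap is zero. Uniqueness of the Herglotz representation gives (a).\qed

\subsection{Proof of (b)}
Use the sign model of $\mathbf w$, in the variable $\zeta=(z-2)/\rho^2$. Its eigenvalues converge to $\Xi_\gamma$. Below, $n\to\infty$ first and then $u\to\infty$.

Condition on $\mathbf w$. At the scale $(\rho,\rho^2)$, consider the path with real parameter $\omega=1+\rho u$ that ends at $\zeta_r=u^2+iy$. It starts at $\zeta_0=\zeta_r+\sum_w(w-u)^{-1}$, and $V=\sum_w(w-u)^{-2}$. As $n\to\infty$, the joint law of these two sums has a limit that does not depend on $u$. Choosing a large constant $y$, we may thus assume that $|\zeta_0-\zeta_r|\le y$ and $V\le y^2$, at an arbitrarily small cost in probability. The constant $L$ of the path then depends only on $y$.

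By \eqref{airy}, $s_{\Ai}(u^2+i\sqrt u)=u+o_\Pro(1)$. On $\{\mathfrak a_1\le u^2/2\}$ we have $|s_{\Ai}'|\le C\Im s_{\Ai}(iu^2)/u^2=O_\Pro(1/u)$ within distance $u$ of $u^2$. Hence $s_W(\zeta_0)-u\to0$, so that $\Phi_0\to0$ in probability. Thickness was established in Proposition \ref{prop:inf}. By \eqref{smallPhi}, with probability tending to one,
\[
yI_k\le\tfrac1{10}\quad\text{and}\quad|Q_k(z_k)-\omega|<\tfrac13|B_k-\omega|\qquad\text{for all }k .
\]

The first bound shows that $M_{k-1}$ has no eigenvalue within $3y$ of $\Re\zeta_{k-1}$. The step from $\zeta_{k-1}$ to $\zeta_k$ has length at most $y$. It therefore crosses no eigenvalue, and ends at distance at least $2y$ from the spectrum. By the spectral theorem,
\[
|Q_k(\Re z_k)-Q_k(z_k)|\le2\Im Q_k(z_k)\le2|Q_k(z_k)-\omega| .
\]
So the Schur complement $B_k-Q_k(\Re z_k)$ has the sign of $B_k-\omega$. By additivity of the inertia,
\[
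\#\{\text{eigenvalues of }M\text{ above }u^2\}=\#\{w\in\mathbf w^{(n)}:w>u\}+\#\{\text{eigenvalues of }W\text{ above }\Re\zeta_0\}.
\]
Apply this at $u+t_1$ and at $u+t_2$, and subtract. The terms involving $W$ cancel with probability tending to one, because the Airy process has a largest point. Thus the number of eigenvalues in $((u+t_1)^2,(u+t_2)^2]$ equals the number of points of $\mathbf w$ in $(u+t_1,u+t_2]$. This holds jointly for finitely many intervals. By (a), $\Xi_\gamma$ has no fixed atoms, so (b) follows.\qed

\end{document}
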